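\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}
\theoremstyle{change}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
{\theorembodyfont{\rmfamily}\newtheorem{Num}[Thm]{}}
\newcommand{\proof}{\par\medskip\rm\emph{Proof. }}
\newcommand{\qed}{\ \hglue 0pt plus 1filll $\Box$}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sC}{\mathsf C}
\newcommand{\stars}{\begin{center}{*}\hspace{1cm}{*}\hspace{1cm}{*}\end{center}}

\begin{document}
\title{\bf Finite geometries of spherical type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite thick geometry of irreducible spherical type and
rank at least $5$ is a building. No group action is assumed, and there is no
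restriction on the parameters or the links. As an application, locally finite
geometries of irreducible affine type and rank at least $6$ are covered by
Bruhat-Tits buildings.
\end{abstract}

A geometry of type $M$ is a simplicial complex whose rank $2$ links are the
generalized polygons prescribed by a Coxeter diagram $M$. The basic question
about these complexes, which goes back to Tits \cite{TitsLocal}, is whether they
come from buildings. Tits showed that the answer is decided by the links of type
$\sC_3$ and $\mathsf H_3$. Such links can be wild. Struyve's free constructions
\cite{Struyve} produce infinite geometries of type $\sC_n$ for every $n$, so a
classification requires some finiteness or compactness.

Under a transitivity assumption the picture is complete. By the work of
Aschbacher \cite{Asch} and Yoshiara \cite{Yos}, the only finite
chamber-transitive geometry of irreducible spherical type which is not a building
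is Neumaier's $\sC_3$ geometry on seven points \cite{Neumaier}; see the
introduction of \cite{PasiniTwo}. Kramer and Lytchak \cite{KL} obtained the
corresponding classification for compact groups and connected panels. They record
as open the question whether there are further finite geometries of type $\sC_n$
which are not buildings; compare also their Problem~1.

Much less is known in the absence of a group. The finite geometries with simply
laced spherical diagrams are buildings, by Tits and Brouwer-Cohen \cite{BC}. For
type $\sC_n$, with $n\geq4$, the same holds if every $\sC_3$ link is either a
building or \emph{flat}, meaning that each point is incident with each plane; see
Pasini-Rees \cite{PR}. Following work of Ott \cite{Ott} and Liebler, Lunardon and
Pasini \cite{LP} established this alternative when the parameters are those of a
known generalized quadrangle. For arbitrary parameters it is open. Surveys are
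given in \cite{LPSurvey} and \cite[Ch.~14]{Pasini}.
\stars
Our main result removes all these additional hypotheses from rank $5$ on.
Geometries are always thick and residually connected, see \ref{Geometries}.

\smallskip\noindent\textbf{Theorem A}
{\em Every finite geometry of irreducible spherical type and rank at least $5$ is
a building. In particular, a finite geometry of type $\sC_n$, with $n\geq5$, is
the building of a classical polar space.}

\smallskip
For type $\sC_4$ we obtain a partial result. It applies, for example, whenever
the automorphism group is transitive on the points.

\smallskip\noindent\textbf{Theorem B}
{\em Let $\Delta$ be a finite geometry of type $\sC_4$. If the link of some point
is a building, or if all points lie in the same number of chambers, then $\Delta$
is a building.}

\smallskip
It follows from Theorem A that the hypothesis of Tits' covering theorem is often
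automatic.

\smallskip\noindent\textbf{Corollary}
{\em Let $\Delta$ be a geometry of type $M$ with finite panels. If every
$\sC_3$ subdiagram of $M$ lies in a $\sC_5$ subdiagram, then $\Delta$ is
$2$-covered by a building. If $M$ is irreducible affine of rank at least $6$,
then the topological universal covering of $\Delta$ is a Bruhat-Tits building.}

\smallskip
The proof of Theorem A avoids the classification of the $\sC_3$ links. We attach
to each finite $\sC_n$ geometry a positive integer, its \emph{index}, which
behaves like the order of a deck group even if no covering by a building exists.
For $n=3$ it exceeds the Ott-Liebler number by one. Integrality arguments then
give two gaps. The index of a $\sC_3$ geometry is either $1$ or large, and a
$\sC_4$ geometry has many more points than any of its maximal subspaces. If no
$\sC_3$ link of a $\sC_5$ geometry is a building, then these two gaps together
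violate an eigenvalue inequality, of the kind that Delsarte \cite{Delsarte}
introduced for codes. Finally, a single $\sC_3$ link which is a building forces
all the others to be buildings.
\stars
Three irreducible spherical diagrams are not settled here.

\smallskip\noindent\textbf{Problem 1}
{\em Is every finite geometry of type $\sC_4$ or $\mathsf F_4$ a building?}
See \ref{GcdProp} for a restriction on possible counterexamples of type $\sC_4$.

\smallskip\noindent\textbf{Problem 2}
{\em Is every finite $\sC_3$ geometry a building or Neumaier's geometry?}
The equations that we use do not decide this, see the remark after \ref{C3Index}.
\stars
Section~1 collects the results that we quote. In Section~2 we define the index
and prove a trace formula. Sections~3 and~4 establish the two gaps, and Section~5
treats type $\sC_5$. The statements above are deduced in Section~6.

\section{Finite geometries and buildings}

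\begin{Num}\textbf{Geometries\ }\label{Geometries}
We use the terminology of \cite[Section~1]{KL}. Thus a \emph{geometry} is a flag
complex with a type function, such that the link of each nonmaximal simplex,
including the empty one, is a chamber complex, and each panel has at least three
chambers. It has \emph{type $M$} if its links of cotype $\{i,j\}$ are generalized
$M_{i,j}$-gons. A \emph{$2$-covering} is a surjective type-preserving simplicial
map which induces isomorphisms on the links of the simplices of corank at most
$2$. If $M$ is spherical, then minimal galleries have bounded length
\cite[1.6]{KL}, so a geometry with finite panels is finite.
\end{Num}

\begin{Thm}[Tits \cite{TitsLocal}]\label{Tits}
(a) A geometry with a disconnected diagram is the join of geometries belonging to
the components. A geometry of type $\mathsf A_n$ is a projective geometry.

(b) A geometry of type $\sC_3$ is a building if and only if any two distinct
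points lie on at most one line.

(c) A geometry of type $M$ is $2$-covered by a building if and only if this holds
for its links of type $\sC_3$ and $\mathsf H_3$. Such a $2$-covering is
universal. In particular, its deck group acts simply transitively on the preimage
of each chamber.
\end{Thm}
See \cite[1.12--1.17]{KL} for these statements in the present language.

\begin{Num}\textbf{\boldmath Geometries of type $\sC_n$\ }
Let $\Delta$ be of type $\sC_n$. We number the types $1,\ldots,n$ along the
diagram, with the double bond between $n-1$ and $n$. A vertex of type $i$ is a
\emph{subspace} of dimension $i$ and \emph{codimension} $n-i$. The subspaces of
dimension $1,2,3$ are the points, lines and planes. Those of codimension $0$ and
$1$ are called \emph{generators} and \emph{subgenerators}. We write $E\subset F$
if $E$ and $F$ are adjacent and $E$ has the smaller dimension, and also $p\in F$
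if $p$ is a point with $p\subseteq F$. We add a subspace $0$ of dimension $0$
which lies in all the others. By \ref{Tits}(a), inclusion is a partial order.

The subspaces of a given subspace $F$ form a projective space. Hence spans and
intersections make sense \emph{inside $F$}, although they need not exist in
$\Delta$. If $F$ has codimension $j\geq1$, then the subspaces properly containing
$F$ form a geometry $\Delta_F$ of type $\sC_j$. For $j=2$ this is a generalized
quadrangle, which we view as a bipartite graph of diameter $4$ and girth $8$.

Two distinct generators are \emph{neighbors} if they contain a common
subgenerator. This subgenerator is unique. Indeed, two of them would meet, inside
one of the generators, in a subspace $W$ of codimension $2$, and we would get a
circuit of length $4$ in $\Delta_W$. The neighbor graph is connected, because
$\Delta$ is a chamber complex.
\end{Num}

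\begin{Num}\textbf{Parameters\ }\label{Parameters}
Suppose now that $\Delta$ is finite and that $n\geq2$. In a thick generalized
polygon, panels of the same type have the same size, and in a projective plane
this holds for all panels. Hence there are integers $x,y\geq2$ such that the
panels of cotype $i<n$ have $x+1$ chambers and those of cotype $n$ have $y+1$
chambers. We use the same \emph{parameters} $(x,y)$ for all the geometries
$\Delta_F$, including those of rank $1$. Higman's inequality for generalized
quadrangles \cite[1.2.3]{PT} says that
\begin{equation}\label{Higman}
y\leq x^2 .
\end{equation}
We put
\[
[j]=\frac{x^j-1}{x-1},\quad [j]!=[1]\cdots[j],\quad
\gb nj=\frac{[n]!}{[j]!\,[n-j]!},\quad \pi_j=\prod_{h=0}^{j-1}(1+x^hy).
\]
If $\Delta$ is a building, then it is the flag complex of a polar space with
$\pi_n$ generators. If in addition $n\geq3$, then this polar space is classical
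by \cite[Ch.~7--9]{TitsLNM}, and
\begin{equation}\label{Classical}
(x,y)\in\{(q,q),\ (q,q^2),\ (q^2,q),\ (q^2,q^3)\}
\end{equation}
for some prime power $q$; see also \cite[Ch.~2]{BVM}.
\end{Num}

\begin{Thm}[Brouwer-Cohen \cite{BC}]\label{NoQuotients}
A $2$-covering $\rho$ from a finite building of irreducible type onto a geometry
is an isomorphism.
\end{Thm}
We recall the argument for type $\sC_n$, with $n\geq3$. By induction, $\rho$ is
an isomorphism on the link of each point. A deck transformation $g\neq1$
therefore fixes no point. It maps no point to a collinear one, since $\rho$ is
injective on the points of a line. So $\tr g=\tr gC=0$, where $C$ is the
collinearity matrix of the polar space. The eigenvalues of $C$ are the valency
$x[n-1](1+x^{n-2}y)$ and the numbers $x^{n-1}-1$ and $-(1+x^{n-2}y)$, see
\cite[Ch.~2]{BVM}. It follows that the trace of $g$ on the second eigenspace is
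$-[n](1+x^{n-2}y)/(x^{n-2}(x+y))$, which is not an algebraic integer.

\section{The index and the trace formula}

In this section $\Delta$ is a finite geometry of type $\sC_n$ with parameters
$(x,y)$. We denote the number of subspaces of codimension $j$ by $v_j$, and the
adjacency matrix of the neighbor graph by $A$. This graph is regular of degree
$y[n]$. For a subspace $F$, let $\one_F$ be the characteristic function of the
set of generators containing $F$, viewed as a column vector.

Given a point $p$ and a generator $S$, let $\mu(p,S)$ be the number of generators
$S'$ containing $p$ such that either $S'=S$, or $S'$ is a neighbor of $S$ whose
common subgenerator with $S$ does not contain $p$. For $n=3$ the next lemma is
Pasini's description of the Ott-Liebler number, see \cite[Ch.~14]{Pasini}.

\begin{Lem}\label{Constant}
The number $\mu(p)=\mu(p,S)$ is positive and independent of $S$.

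\proof
For $n=1$ it equals $1$. Let $n\geq2$ and fix a subgenerator $H$. Let $s$ be the
number of generators containing $H$ and $p$. Let $\Lambda$ be the set of pairs
$(W,H'')$, where $W\subset H$ has codimension $2$ and does not contain $p$, and
where $H''$ is a subgenerator containing $W$ and $p$ which has distance $4$ from
$H$ in $\Delta_W$. We claim that every generator $S\supset H$ satisfies
\begin{equation}\label{MuFormula}
\mu(p,S)=|\Lambda|+\begin{cases}1&\text{if }p\in H,\\ s&\text{if }p\notin H.\end{cases}
\end{equation}
The second summand accounts for those $S'$ which contain $H$. Any other $S'$
counted by $\mu(p,S)$ shares with $S$ a subgenerator $H'\neq H$, with
$p\notin H'$. Let $W$ be the intersection of $H$ and $H'$ inside $S$, and let
$H''$ be the span of $W$ and $p$ inside $S'$. Then $(H,S,H',S',H'')$ is a path
without backtracking in $\Delta_W$, so $(W,H'')\in\Lambda$. Conversely, for
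$(W,H'')\in\Lambda$ there is exactly one path $(H,S,H',S',H'')$ in $\Delta_W$.
Here $p\notin H'$, because $H'$ and $H''$ meet in $W$ inside $S'$. The two
constructions are mutually inverse, and (\ref{MuFormula}) follows.

Thus $\mu(p,-)$ takes the same value on neighbors and is constant. It is positive
because some generator contains $p$.
\qed
\end{Lem}

\begin{Num}\textbf{The index\ }\label{Index}
We call $N=\pi_n/v_0$ the \emph{index} of $\Delta$. We write $N_F$ for the index
of $\Delta_F$, and we put $N_F=1$ if $F$ is a generator. So a subspace $F$ of
codimension $j$ lies in $\pi_j/N_F$ generators. Buildings have index $1$. In
particular, $N_F=1$ for $j\leq2$.

By the definition of $\mu$ we have
$A\one_p=(y[n-1]-1)\one_p+\mu(p)\one_0$. Summing over all generators, we get
$(1+x^{n-1}y)\pi_{n-1}/N_p=\mu(p)v_0$. Therefore
\begin{equation}\label{Multiplicative}
N=\mu(p)N_p\qquad\text{and}\qquad \mu(p)\leq1+x^{n-1}y,
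\end{equation}
with equality on the right if and only if $p$ lies in every generator. By
induction, the index is a positive integer.
\end{Num}

\begin{Lem}\label{MuOne}
Suppose that $\mu(p)=1$, and let $L$ be a line through $p$ and a point $c\neq p$.
Then $L$ is the only line through $p$ and $c$, and $N_c=N_L$.

\proof
Choose a generator $S\supseteq L$. Any line $L'$ through $p$ and $c$ is a point
of $\Delta_c$. Suppose that a generator $S'\neq S$ is counted by the number
$\mu(L',S)$ in $\Delta_c$. Its common subgenerator with $S$ contains $c$ but not
$L'$, and hence it does not contain $p$. Then $\mu(p,S)$ counts both $S$ and
$S'$, a contradiction. Since $\mu(L',S)>0$, we conclude that $L'\subseteq S$ and
that $\mu(L',S)=1$. So $L'=L$, and $N_c=N_L$ by (\ref{Multiplicative}).
\qed
\end{Lem}

For a building, the neighbor graph is a dual polar graph, with eigenvalues
\[
\theta_i=y[n-i]-[i],\qquad i=0,\ldots,n,
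\]
see \cite[9.4]{BCN}. These numbers decrease strictly, and
\begin{equation}\label{Differences}
\theta_i-\theta_{n-h}=[n-i-h](x^i+x^hy)\qquad\text{for }i+h\leq n.
\end{equation}
We show that no other eigenvalues occur in general.

\begin{Prop}\label{TraceProp}
If $F$ has codimension $j$, then
\begin{equation}\label{Lowering}
(A-\theta_{n-j})\,N_F\one_F=\sum_E N_E\one_E ,
\end{equation}
where $E$ runs over the hyperplanes of $F$. For $0\leq j\leq n$ we have
\begin{equation}\label{Product}
\prod_{h=0}^{j-1}(A-\theta_{n-h})=[j]!\sum_{\mathrm{codim}\,F=j}N_F\one_F\one_F^T .
\end{equation}
All eigenvalues of $A$ are among the $\theta_i$. Their multiplicities $m_i\geq0$
satisfy $m_0=1$ and
\begin{equation}\label{Trace}
v_j=\sum_{i=0}^{n-j}m_i\gb{n-i}{j}\prod_{h=0}^{j-1}\frac{x^i+x^hy}{1+x^hy}.
\end{equation}

\proof
The value of $A\one_F$ at $S$ is the number of neighbors $S'$ of $S$ which
contain $F$. For $y[j]\one_F(S)$ of them, the common subgenerator contains $F$.
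For the others it meets $F$, inside $S'$, in a hyperplane $E$ of $F$ with
$E\subset S$. We fix such an $E$ and view $F$ as a point of $\Delta_E$. By
\ref{Constant} and (\ref{Multiplicative}), there are $N_E/N_F-\one_F(S)$
neighbors belonging to $E$. Since $F$ has $[n-j]$ hyperplanes, we obtain
(\ref{Lowering}).

Inside a generator $S$ there are $[j]!$ maximal chains descending from $S$ to a
given subspace of codimension $j$. Hence (\ref{Product}) follows if we apply
(\ref{Lowering}) repeatedly, starting with $\one_S$. For $j=n$ the right-hand
side of (\ref{Product}) is annihilated by $A-\theta_0$. This proves the claim
about the eigenvalues, and $m_0=1$ holds because the neighbor graph is connected.
Finally, the right-hand side of (\ref{Product}) has trace $[j]!\,\pi_jv_j$.
Computing the trace of the left-hand side by means of (\ref{Differences}), we get
(\ref{Trace}).
\qed
\end{Prop}

\section{\boldmath Finite geometries of type $\sC_3$}

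We begin with a consequence of the standard divisibility condition for
generalized quadrangles. It applies to the parameters of every finite $\sC_n$
geometry.

\begin{Lem}\label{Gcd}
The number $x+y$ divides $x^2(x^2-1)$. Every common divisor of two of the three
numbers $x+y$, $1+x^2y$ and $x^3-1$ divides $x-1$.

\proof
For $n=2$ we have $v_1=(1+x)(1+xy)$, and (\ref{Trace}) gives
$(x+y)m_1=xy(1+x)(1+y)$. Reduction modulo $x+y$ yields the first claim. Since
$(1+x^2y)+(x^3-1)=x^2(x+y)$, a common divisor of two of the three numbers is
prime to $x$ and divides all of them. So it divides both $x^2-1$ and $x^3-1$.
\qed
\end{Lem}

For the rest of this section $\Delta$ is finite of type $\sC_3$, with index $N$.
The multiplicities in the next proof go back to Ott and Liebler, see
\cite{Ott,LPSurvey}.

\begin{Lem}\label{C3Index}
(a) The geometry $\Delta$ is a building if and only if $N=1$.

(b) We have $N\equiv1\pmod x$. If $N>1$, then $N\geq2x+1$.

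(c) We have $N\leq1+y^3$. If $y$ divides $x^2$, then $N\equiv1\pmod{xy}$.

\proof
If $N=1$, then $\mu(p)=1$ for all points $p$, so (a) follows from \ref{MuOne}
and \ref{Tits}(b). Counting flags, we get $v_0=\pi_3/N$, $v_1=[3]v_0/\pi_1$ and
$v_2=[3]v_0/\pi_2$. We put $\alpha=N-1$ and solve the equations (\ref{Trace}) for
$j=2,1,0$ in turn. The result is
\begin{align*}
Nm_1\,x(x+y)&=[3](1+xy)(x^2y-\alpha),\\
Nm_2\,x(x^2+y)&=[3](1+x^2y)(x^2y^2+\alpha),\\
Nm_3\,(x+y)(x^2+y)&=(1+xy)(1+x^2y)(y^3-\alpha).
\end{align*}
The last two equations give (c), and the first one shows that $x$ divides
$\alpha$.

It remains to exclude $\alpha=x$. In this case $x+1$ divides
$Nv_2=[3](1+x^2y)$, and hence it divides $y+1$. Thus $y\geq x$ and
$\gcd(x+y,x+1)\leq2$. By the first equation, $x+y$ divides $[3](1+xy)(xy-1)$ and
is therefore prime to $x$. Now \ref{Gcd} shows that $x+y$ divides $(x+1)(x-1)$.
So $x+y\leq2(x-1)$, which contradicts $y\geq x$.
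\qed
\end{Lem}

These equations have solutions which belong neither to a building nor to a flat
geometry. An example is $(x,y,N)=(11,19,23)$, with
$(m_1,m_2,m_3)=(8379,\,377435,\,34185)$.

\begin{Lem}\label{C3Count}
Let $a$ be a point and $\ell$ a line, and let $s$ be the number of planes
containing both. Consider the pairs $(b,\ell')$, where $b\neq a$ is a point of
$\ell$ and $\ell'$ is a line through $a$ and $b$. There are $N+xs$ such pairs if
$a\notin\ell$, and $N+x-1$ if $a\in\ell$.

\proof
We have $\mu(a)=N$. By (\ref{MuFormula}), the number of pairs in which $\ell'$
has distance $4$ from $\ell$ in $\Delta_b$ is $N-s$ or $N-1$, respectively. In
the remaining pairs $\ell'$ and $\ell$ are coplanar. If $a\notin\ell$, then each
of the $s$ planes contributes $x+1$ pairs. If $a\in\ell$, then $\ell'=\ell$ and
there are $x$ choices for $b$.
\qed
\end{Lem}

\section{\boldmath Finite geometries of type $\sC_4$}

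\begin{Num}\textbf{Notation\ }
Throughout this section $\Delta$ is finite of type $\sC_4$, with index $N$. We put
\[
k=\frac{v_0}{\pi_2}=\frac{(1+x^2y)(1+x^3y)}N .
\]
The number of lines is $v_2=\gb42k$, where $\gb42=(1+x^2)[3]$. For $j=3$ and
$j=2$, the trace formula (\ref{Trace}) reads
\begin{gather}
v_3=[4]+m_1\frac{x^2(x+y)}{1+x^2y},\label{Points4}\\
\gb42(1+y)(1+xy)(k-1)=x(x+y)\bigl([3](1+y)m_1+(x^2+y)m_2\bigr).\label{Lines4}
\end{gather}
\end{Num}

Our first result concerns classical parameters only, and so it falls within the
scope of \cite{LP,PR}. We give a direct proof.

\begin{Prop}\label{Propagation}
If the link of some point is a building, then $\Delta$ is a building.

\proof
The parameters are as in (\ref{Classical}), and $N\leq1+x^3y$ holds by
(\ref{Multiplicative}). Call a point $p$ \emph{singular} if $N_p>1$. By
\ref{C3Index}(a), \ref{Tits}(c) and \ref{NoQuotients}, it suffices to show that
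there are no singular points.

\medskip
\emph{Claim: Every singular point $p$ satisfies $\mu(p)=1$.}\\
The number $g=\min\{x,y\}$ divides $x$ and $y$. If we multiply (\ref{Lines4}) by
$N$ and use that $x$ and $y$ are powers of $q$, we see that
$N\equiv1\pmod{xg}$. By \ref{C3Index}(c) we have $N_p\equiv1\pmod{xy}$, and hence
$\mu=\mu(p)\equiv1\pmod{xg}$. Suppose that $\mu>1$. If $y\geq x$, then
$N\geq(1+xy)(1+x^2)>1+x^3y$, which is impossible. So $(x,y)=(q^2,q)$. From
\ref{C3Index}(c) and $N\leq1+q^7$ we get
\[
N_p=1+q^3\qquad\text{and}\qquad\mu=1+jq^3,\quad\text{with }1\leq j\leq q-1 .
\]
Consequently
\[
v_0=\frac{(1+q)(1+q^5)(1+q^7)}{\mu},\qquad
v_2=\frac{(1+q^4)(1+q+q^2)}{(1+q)^2}\,v_0 .
\]
The numerator of the last fraction is congruent to $2$ modulo $1+q$ and is not
divisible by $4$. Hence $(1+q)^2$ divides $2v_0$. This rules out $q=2$, where
$v_0=1419$. For $q\geq3$ it shows that $1+q$ divides $v_0$, so that $\mu$ divides
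$(1+q^5)(1+q^7)$. Multiplying by $j^3$ and using $jq^3\equiv-1\pmod\mu$, we find
that $\mu$ divides the positive integer
\[
r=(q^2-j)(q+j^2).
\]
If $j=1$, then $r-\mu=(q-2)(q+1)$ lies strictly between $0$ and $\mu$. If
$j=q-1$, then $\mu-r=q(q-1)(q-2)>0$. If $2\leq j\leq q-2$, then $q+j^2\leq jq$
and again $r<\mu$. Each case is contradictory, and the claim follows.

\medskip
By the claim and \ref{MuOne}, a point $c$ which is collinear with a singular
point is joined to it by a unique line, and $N_c=1$. In particular, each
generator contains at most one singular point. We assume now that $p$ is
singular. By (\ref{Multiplicative}) there are generators $S$ with $p\notin S$.
Each of them has a unique neighbor $S'$ containing $p$. Let $H_S$ denote the
common subgenerator.

\medskip
\emph{Claim: The points of $S$ collinear with $p$ are those of $H_S$.}\\
The points of $H_S$ are joined to $p$ inside $S'$. Conversely, let $L$ be a line
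through $p$ and $c\in S$. Applying \ref{Constant} to the point $L$ of $\Delta_c$,
we find a neighbor of $S$ which contains $L$ and whose common subgenerator with
$S$ contains $c$. This neighbor is $S'$, so $c\in H_S$.

\medskip
Since $S$ has $x^3$ points outside $H_S$, there is a nonsingular point $b$ which
is not collinear with $p$. No generator contains both $b$ and $p$.

\medskip
\emph{Claim: There is a $2$-covering $\rho:\Delta_b\to\Delta_p$.}\\
Given $F\supset b$, choose a generator $S\supseteq F$. Inside $S$, the subspaces
$F$ and $H_S$ meet in a hyperplane $E\neq0$ of $F$. Its points are the points of
$F$ collinear with $p$, so $E$ does not depend on $S$. Let $\rho(F)$ be the span
of $E$ and $p$ inside $S'$. This does not depend on $S$ either. Indeed, let
$c\in E$ and let $L$ be the unique line through $c$ and $p$. Then $\rho(F)=L$ if
$E=c$, and otherwise $\rho(F)$ is the span of $E$ and $L$ in the polar space
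$\Delta_c$.

For each generator $S$ containing $b$, the map $\rho$ takes the poset of
subspaces between $b$ and $S$ isomorphically onto the poset of subspaces between
$p$ and $S'$. So $\rho$ is simplicial and type-preserving, and it is bijective on
those panels in which the generator is fixed. If $F$ is a subgenerator, then $F$
and $\rho(F)$ have distance $4$ in the quadrangle $\Delta_E$. The paths
$(F,S,H_S,S',\rho(F))$ show that $\rho$ maps the generators containing $F$
bijectively onto those containing $\rho(F)$. Thus $\rho$ is bijective on all
panels. It follows that $\rho$ is surjective, and that it induces on each rank
$2$ link a covering between connected graphs with the same finite number of
edges. Such a covering is an isomorphism. This proves the claim.

\medskip
Since $\Delta_b$ is a building, so is $\Delta_p$, by \ref{NoQuotients}. This
contradicts $N_p>1$.
\qed
\end{Prop}

Next we exclude the possibility that every point lies in every generator. If the
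point links are buildings or flat, this follows from \cite{PR}. The general case
rests on a congruence modulo $x^2$ which comes from the lines.

\begin{Prop}\label{NotFlat}
We have $m_1>0$.

\proof
Suppose that $m_1=0$. Then $v_3=[4]$, so every point lies in every generator. By
(\ref{Multiplicative}) all point links have the same index $\nu=N/(1+x^3y)$, and
\[
\nu k=1+x^2y .
\]
As $N>1$, we have $\nu>1$ by \ref{Propagation}. Two distinct points are joined by
exactly one line in each generator, and hence by $v_0/\pi_2=k$ lines altogether.
In particular, $k$ is an integer.

Let $U$ be the plane-line incidence matrix, let $R$ be the line-generator
incidence matrix, and put $G=U^TU$. Each line lies in $(1+x)(1+xy)$ planes, so
\begin{equation}\label{TraceG}
\tr G=(1+x)(1+xy)\gb42k .
\end{equation}
We compute this trace modulo $x^2$ in a second way. Let $h_p$ be the
characteristic function of the set of lines through $p$. Let $V$ be the space of
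real functions on the lines which is spanned by the $h_p$ and the columns of $R$.

\medskip
\emph{Claim: The space $V$ is $G$-invariant, and}
\[
\tr(G|_V)=(1+x)(1+xy)\gb42+(1+x)x(x+y)m_2 .
\]
By (\ref{Lowering}), the row of $GR$ belonging to a line $L$ is the transpose of
\[
\sum_{P\supset L}\ \sum_{L'\subset P}\one_{L'}
=\sum_{P\supset L}(A-\theta_3)\one_P=(1+x)(A-\theta_3)\one_L,
\]
where $P$ runs over planes and $L'$ over lines. Thus $GR=(1+x)R(A-\theta_3)$. By
(\ref{Product}) we have $[2]R^TR=(A-\theta_4)(A-\theta_3)$, so the kernel of $R$
is the sum of the eigenspaces for $\theta_3$ and $\theta_4$. Hence $G$ preserves
the image of $R$. On this image it has the eigenvalue $(1+x)[3](1+xy)$, belonging
to the constants, and $m_2$ further eigenvalues equal to $(1+x)x(x+y)$.

If $p\notin L$, then each of the $\pi_2$ generators on $L$ contains exactly one
plane through $L$ and $p$. So there are $1+xy$ such planes. It follows that
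\[
Gh_p=(1+x)(1+xy)(1+xh_p).
\]
The $h_p$ are linearly independent, since their Gram matrix has entries $[3]k$
on the diagonal and $k$ elsewhere. Their differences therefore span a space of
dimension $[4]-1=x[3]$, on which $G$ acts as the scalar $x(1+x)(1+xy)$. This
space is orthogonal to the image of $R$, because each generator contains $[3]$
lines through each point. The two spaces span $V$, as $\sum_ph_p$ is constant.
Adding up the eigenvalues, we obtain the claim.

\medskip
\emph{Claim: The only possible eigenvalues of $G$ on $V^\perp$ are $0$ and
$x^2(1+y)$.}\\
Let $P$ be a plane and $L$ a line. Let $t(P,L)$ be the number of their common
points, and let $s(P,L)$ be the number of generators containing both. We show
that
\begin{equation}\label{Cubic}
(UG)(P,L)=\nu\,t(P,L)+x\,s(P,L)+x^2(1+y)\,U(P,L).
\end{equation}
The left-hand side counts the pairs $(L',P')$ of a line and a plane with
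$P\supset L'\subset P'\supset L$. If $L'\neq L$, then these two lines have
exactly one common point $p$, which lies in $P$. For fixed $p$, the pairs are
counted by \ref{C3Count}, applied to $\Delta_p$. If $L\not\subset P$, we get
$t(\nu+xs)$ pairs. This equals $\nu t+xs$, because $s>0$ implies $t=1$. If
$L\subset P$, then $t=1+x$ and $s=1+y$, and the total number of pairs is
\[
(1+x)(1+xy)+(1+x)(\nu+x-1)=\nu t+xs+x^2(1+y).
\]
This proves (\ref{Cubic}). The functions $t(P,-)$ and $s(P,-)$ lie in $V$. For
$f\in V^\perp$ we have therefore $UGf=x^2(1+y)Uf$, whence $G^2f=x^2(1+y)Gf$. The
claim follows.

\medskip
Put $K=\gb42(1+xy)(k-1)$. The two claims and (\ref{TraceG}) give
\[
K\equiv x(x+y)m_2\pmod{x^2}.
\]
On the other hand, (\ref{Lines4}) says that $(1+y)K=x(x+y)(x^2+y)m_2$. Hence
$(1+y)K\equiv yK$, that is, $K\equiv0\pmod{x^2}$. We conclude that
\[
k\equiv1\quad\text{and}\quad\nu\equiv1\pmod{x^2}.
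\]
By (\ref{Higman}) we have $\nu k<(1+x^2)^2$. Since $\nu>1$, this forces $k=1$.

Now $v_0=\pi_2$, so every line lies in every generator. Choose a plane $P$ and a
generator $S$ not containing it. Evaluating (\ref{Lowering}) for $F=P$ at $S$, we
see that $[3]$ neighbors of $S$ contain $P$. But $P$ lies in only
$1+y\leq1+x^2$ generators, a contradiction.
\qed
\end{Prop}

\begin{Cor}\label{Gap}
A finite geometry of type $\sC_4$ has at least
\[
[4]+\frac{x^2(x+y)}{x-1}
\]
points.

\proof
By (\ref{Points4}), the number $1+x^2y$ divides $m_1(x+y)$. So it divides
$m_1(x-1)$, by \ref{Gcd}. From \ref{NotFlat} we get $m_1\geq(1+x^2y)/(x-1)$, and
we substitute this into (\ref{Points4}).
\qed
\end{Cor}

\section{\boldmath The classification of the finite geometries of type~$\sC_5$}

\begin{Thm}\label{C5}
Every finite geometry $\Delta$ of type $\sC_5$ is a building.
\end{Thm}
The proof is given at the end of this section. The geometry has $v_4$ points and
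$v_3$ lines. Let $t=(1+x)v_3$ be the number of incident point-line pairs. We
estimate the quantity
\[
\Psi=\pi_3\,(t-[4]v_4)
\]
from both sides.

\begin{Lem}\label{Upper}
We have $\Psi<[4]^2(x+y)\,v_0$.

\proof
The trace formula (\ref{Trace}) gives
\begin{align*}
v_4&=[5]+m_1\frac{x^3(x+y)}{1+x^3y},\\
v_3&=\frac{[5][4]}{[2]}+m_1\frac{[4]x^2(x+y)}{1+x^2y}
+m_2\frac{x^3(x+y)(x^2+y)}{(1+xy)(1+x^2y)} .
\end{align*}
The constant terms cancel in $\Psi$, and we get $\Psi=a_1m_1+a_2m_2$, where
\begin{align*}
a_1&=[4]x^2(x+y)(1+y)(1+xy)\frac{1+x^4y}{1+x^3y},\\
a_2&=[2]x^3(x+y)(x^2+y)(1+y).
\end{align*}
We compare this with the trace of $Q=(A-\theta_3)(A-\theta_4)$. No eigenvalue of
$A$ lies strictly between $\theta_4$ and $\theta_3$, so $Q$ is positive
semidefinite. By (\ref{Differences}), its values at $\theta_1$ and $\theta_2$ are
\[
b_1=[2][3]x^2(1+y)(1+xy)\qquad\text{and}\qquad b_2=[2]x^3(x+y)(1+y).
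\]
Since $1+x^4y<[2](1+x^3y)$ and $x[3]<[4]$, we have
\[
\frac{a_1}{b_1}<\frac{[4]}{[3]}(x+y)\qquad\text{and}\qquad
\frac{a_2}{b_2}=x^2+y<\frac{[4]}{[3]}(x+y).
\]
It follows that $\Psi\leq\frac{[4]}{[3]}(x+y)\tr Q$. Now $\tr A=0$ and
$\tr A^2=y[5]v_0$, and therefore
\[
\frac{\tr Q}{v_0}=y[5]+(y[2]-[3])(y-[4])=[3][4]-[2]\,y\,([3]-y).
\]
By (\ref{Higman}) this is smaller than $[3][4]$.
\qed
\end{Lem}

\begin{Lem}\label{Lower}
If $N_L>1$ holds for all lines $L$, then $\Psi>[4]^2(x+y)\,v_0$.

\proof
By \ref{C3Index}(b), each line lies in at most $\pi_3/(2x+1)$ generators. Each
generator contains $[5][4]/[2]$ lines. Hence
\[
\pi_3t\geq(2x+1)[5][4]\,v_0 .
\]
Applying \ref{Gap} to the links of the points, we get
\[
t\geq\frac{x^4-1+x^2(x+y)}{x^4-1}\,[4]v_4 .
\]
By (\ref{Higman}) we have $x^4-1+x^2(x+y)<x^3(2x+1)$, and so
\[
t-[4]v_4\geq\frac{x^2(x+y)}{x^4-1+x^2(x+y)}\,t>\frac{x+y}{x(2x+1)}\,t .
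\]
Together these inequalities yield $\Psi>[5][4](x+y)v_0/x$. The claim follows,
since $[5]>x[4]$.
\qed
\end{Lem}

\noindent\emph{Proof of Theorem \ref{C5}.}
By \ref{Upper} and \ref{Lower} there is a line $L$ with $N_L=1$, and $\Delta_L$
is a building by \ref{C3Index}(a). Let $p\in L$. Then $L$ is a point of the
$\sC_4$ geometry $\Delta_p$, which is a building by \ref{Propagation}. Hence
$\Delta_{L'}$ is a building for every line $L'$ through $p$. The incidence graph
of points and lines is connected, so this holds for all lines $L'$ of $\Delta$.
The $\Delta_{L'}$ are precisely the links of type $\sC_3$. Thus $\Delta$ is a
building, by \ref{Tits}(c) and \ref{NoQuotients}.
\qed

\section{Consequences and applications}

\begin{Prop}\label{Covering}
Let $\Delta$ be a geometry of type $M$ with finite panels, and suppose that every
$\sC_3$ subdiagram of $M$ lies in a $\sC_5$ subdiagram. Then $\Delta$ is
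$2$-covered by a building.

\proof
Links of spherical type are finite by \ref{Geometries}. There are none of type
$\mathsf H_3$, since finite thick generalized pentagons do not exist \cite{FH}.
Every link of type $\sC_3$ occurs as a link in a finite geometry of type $\sC_5$,
and is a building by \ref{C5}. Now we apply \ref{Tits}(c).
\qed
\end{Prop}

\noindent\emph{Proof of Theorem A.}
The irreducible spherical diagrams of rank $n\geq5$ are $\mathsf A_n$, $\sC_n$,
$\mathsf D_n$, $\mathsf E_6$, $\mathsf E_7$ and $\mathsf E_8$. All of them satisfy
the hypothesis of \ref{Covering}, and the resulting $2$-covering is an
isomorphism by \ref{NoQuotients}.
\qed

\medskip\noindent\emph{Proof of the Corollary.}
The first assertion is \ref{Covering}. An irreducible affine diagram of rank at
least $6$ is simply laced, or of type $\widetilde{\mathsf B}_n$ or
$\widetilde{\sC}_n$ with $n\geq5$. So \ref{Covering} provides a $2$-covering
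$\rho$ by an affine building. The link of a vertex in this building is a join of
finite irreducible buildings. By \ref{Tits}(a) and \ref{NoQuotients}, the map
$\rho$ is an isomorphism on each such link, and hence it is a topological
covering. Affine buildings are contractible, and the thick irreducible ones of
rank at least $4$ are Bruhat-Tits buildings by \cite{TitsAffine}.
\qed

\medskip
We return finally to type $\sC_4$.

\begin{Prop}\label{GcdProp}
Let $\Delta$ be a finite geometry of type $\sC_4$. Then the greatest common
divisor $d$ of the indices $N_p$ of the point links divides $x-1$.

\proof
Let $B$ be the matrix indexed by the points which has zero diagonal, and whose
entry at $(p,c)$, for $p\neq c$, is $N_c$ times the number of lines through $p$
and $c$. Counting the generators containing $p$ and $c$, we find that
\[
\bigl(\one_p^T\one_c\,N_c\bigr)_{p,c}=\pi_2\bigl(B+(1+x^2y)I\bigr).
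\]
This matrix has the same nonzero eigenvalues as $\sum_pN_p\one_p\one_p^T$, with
the same multiplicities. By (\ref{Product}) and (\ref{Differences}) there are
$1+m_1$ of them, and $m_1$ are equal to $\pi_2x^2(x+y)$. We have $m_1>0$ by
\ref{NotFlat}, and $v_3>1+m_1$ by (\ref{Points4}). Hence both $x^3-1$ and
$-(1+x^2y)$ are eigenvalues of $B$. Since $B/d$ is an integer matrix, $d$ divides
these two numbers. The claim follows from \ref{Gcd}.
\qed
\end{Prop}

\noindent\emph{Proof of Theorem B.}
The first case is \ref{Propagation}. A point $p$ lies in $[3]!\,\pi_3/N_p$
chambers. In the second case all $N_p$ are therefore equal, and they divide $x-1$
by \ref{GcdProp}. By \ref{C3Index} they are equal to $1$, and we are back in the
first case.
\qed

\end{document}
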